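\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{midpointlemma}[theorem]{Midpoint Lemma}
\newtheorem{connectivitylemma}[theorem]{Connectivity Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ang}{\sphericalangle}

\begin{document}

\title[A small fraction of the maximal volume]{The Topological Type of Manifolds with a Small Fraction of the Maximal Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No Riemannian $n$--manifold with sectional curvature $\geq 1$ has more volume than the unit sphere. We show that, when $n$ is large, a simply connected one that has at least $n^{-1/13}$ times this volume is homeomorphic to a sphere. So the pinching constant in the volume sphere theorem tends to zero with the dimension. The complex projective spaces show that it cannot decay faster than $n^{-1/2}$.
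\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected Riemannian $n$--manifold with $\sec M\geq 1$. By Bishop's inequality, the ratio
\begin{equation*}
\theta(M)=\frac{\vol M}{\vol S^n}
\end{equation*}
is at most $1$. If $\theta(M)>\frac12$, then no ball of radius $\frac\pi2$ covers $M$, and the Diameter Sphere Theorem of Grove and Shiohama \cite{GS} says that $M$ is homeomorphic to $S^n$. The constant $\frac12$ is attained by $\R P^n$.

We show that in high dimensions the fundamental group is the only reason for this constant. A vanishing fraction of the maximal volume already determines the topology of the universal cover.

\begin{maintheorem}
There is an $n_0$ so that every closed, simply connected Riemannian manifold $M$ of dimension $n\geq n_0$ with
\begin{equation}\label{hyp}
\sec M\geq 1\qquad\text{and}\qquad \vol M\geq n^{-1/13}\vol S^n
\end{equation}
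is homeomorphic to $S^n$.
\end{maintheorem}

The closest earlier result is due to Grove and Petersen \cite{GP}, who classified the manifolds whose volume is almost maximal for their radius. For radius $\frac\pi2$, their theorem gives an $\varepsilon(n)>0$ so that $\theta(M)>\frac12-\varepsilon(n)$ forces $M$ to be homeomorphic to $S^n$ or $\R P^n$. Pro, Sill, and Wilhelm \cite{PSW} improved the conclusion to diffeomorphism when the radius is at most $\frac\pi2$. For $\theta(M)>1-\varepsilon(n)$, diffeomorphism is due to Otsu, Shiohama, and Yamaguchi \cite{OSY}. These theorems concern manifolds that are Gromov--Hausdorff close to an extremal space. To our knowledge, no sphere theorem with only these hypotheses was known for any fixed ratio below $\frac12$ in all large dimensions.

Passing to the universal cover preserves (\ref{hyp}). In even dimensions, Synge's Theorem gives $|\pi_1(M)|\leq 2$, and the quotient of a sphere by a free involution has the homotopy type of $\R P^n$. Hence we get the following.

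\begin{corollary}
If $n\geq n_0$ and $M$ satisfies (\ref{hyp}), then the universal cover of $M$ is homeomorphic to $S^n$. If $n$ is also even, then $M$ is homeomorphic to $S^n$ or homotopy equivalent to $\R P^n$.
\end{corollary}

Three examples show what can and cannot be improved.

\smallskip\noindent 1. With $1\leq \sec\leq 4$, the space $\mathbb{C}P^{n/2}$ has volume $\frac1{2\pi}\vol S^{n+1}$, so its ratio is asymptotic to $(2\pi n)^{-1/2}$. The optimal pinching constant in even dimensions therefore lies between two negative powers of $n$.

\smallskip\noindent 2. The theorem fails if $\sec\geq1$ is weakened to $\mathrm{Ric}\geq n-1$. The product Einstein metric on $S^2\times S^{n-2}$ has ratio $2\left(\frac{n-3}{n-1}\right)^{(n-2)/2}$, which tends to $2/e$.

\smallskip\noindent 3. The theorem fails for Alexandrov spaces. For $k,l\geq2$, the spherical join $\R P^k*\R P^l$ is simply connected and has curvature $\geq1$ and ratio $\frac14$. It is not a homotopy sphere.

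\smallskip
Our Main Theorem follows from \cite{GS} and the next result, which describes the geometry of these manifolds.

\begin{theorem}\label{geometry}
Given $\varepsilon>0$, the following hold for all sufficiently large $n$ and every closed, simply connected $n$--manifold $M$ that satisfies (\ref{hyp}).

\noindent 1. There are more than $\sqrt n/(\log n)^2$ points of $M$ whose pairwise distances exceed $\frac\pi2$.

\noindent 2. $M$ is globally $(\lfloor\sqrt n\rfloor,\varepsilon)$--strained. That is, there are $\lfloor\sqrt n\rfloor$ pairs of points so that the distance within each pair exceeds $\pi-\varepsilon$, and points of different pairs have distance within $\varepsilon$ of $\frac\pi2$. In particular, $\diam M>\pi-\varepsilon$.
\end{theorem}

The work in \cite{GP} was prompted by Alexandrov's problem of bounding the area of a convex surface in terms of its diameter. Part 2 gives a high dimensional bound of this kind: for each $D<\pi$, simply connected manifolds with $\sec\geq1$ and diameter $\leq D$ have $\theta\leq C(D)\,n^{-1/13}$. No such bound holds for the radius. The purse of \cite{GP} with radius $\frac\pi2$ is a limit of smooth spheres, and its ratio is $\frac12$.

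\begin{remark}
We do not determine the diffeomorphism type. By \cite{GW}, $q$ points with pairwise distances $>\frac\pi2$ place $M$ in the Gromoll group $\Gamma^n_{q-1}$, so Part 1 restricts the smooth structure. Large diameter alone does not make it standard: Galaz-Garc\'{\i}a, Qian, Tadman, and Tuschmann \cite{GQTT} have found exotic spheres with $\sec>1$ and diameter arbitrarily close to $\pi$.
\end{remark}

The number $n_0$ that comes from our proof is very large, and we do not expect the exponent $\frac1{13}$ to be optimal. Example 1 suggests the following.

\bigskip
\noindent\textbf{Sharp Volume Question:} \emph{Is every closed, simply connected $n$--manifold with $\sec\geq1$ and volume $>\frac1{2\pi}\vol S^{n+1}$ homeomorphic to $S^n$?}
\bigskip

The proof does not use Gromov--Hausdorff limits. Fix $p\in M$. By concentration of measure, a typical $q\in M$ is at distance close to $\frac\pi2$ from $p$. A volume count shows that the almost minimal paths from $p$ to $q$ fall into at most $C\theta^{-2}$ small clusters. As $q$ varies, the clusters form a covering space of the set of typical points. For $\R P^n$ this is the usual double cover.

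We then use Morse theory to show that the typical points contain a large open set with the same fundamental group as $M$. This step needs $M$ to be a manifold, and it is the step that fails in Example 3. When $M$ is simply connected, the cover is trivial over this set, and concentration on the sphere of directions at $p$ puts nearly all minimal geodesics in one sheet. As a result, almost minimal paths cannot be shortened by much when they are extended a little past length $\frac\pi2$. This produces points at distance greater than $\frac\pi2$.

Several ingredients come from elsewhere. Concentration of measure in this setting is due to Gromov and Milman \cite{GM}, and the gradient exponential map to Perelman and Petrunin (see \cite{Pet}). Morse theory for partially convex functions goes back to Sha \cite{Sha} and Wu \cite{Wu}. We construct our Morse function by sliding distance-squared functions under a graph, as in \cite{Cab}. The interleaving of clusters is borrowed from persistent homology \cite{CCG}.

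Notation is fixed in Section 2, the comparison results that we need are collected in Section 3, and Section 4 contains the proof of Theorem \ref{geometry}.

\section{Conventions and Notations}

From now on $M$ is a closed, connected $n$--manifold that satisfies (\ref{hyp}), and $\theta=\theta(M)$. We write $\mu$ and $\sigma$ for the volume measures of $M$ and $S^n$, scaled to have total mass $1$. Minimal geodesics are called \emph{segments}, and $\uparrow_y^x$ is the initial direction of a segment from $y$ to $x$. We set
\begin{equation*}
c(x,y)=\cos d(x,y),\qquad \ell_y(x)=\left(\cos d(y,x),\ \sin d(y,x)\uparrow_y^x\right).
\end{equation*}
Thus $\ell_y$ takes $M$ to the unit sphere $S^n\subset\R\oplus T_yM$. It is single valued off the cut locus of $y$. On the cut locus any choice of segment may be used.

We let $B(A,r)$ be the open $r$--neighborhood of $A$. A set is \emph{$\rho$--separated} if its distinct points are more than $\rho$ apart. A \emph{$\rho$--chain} is a finite sequence whose consecutive points are at most $\rho$ apart. The \emph{excess} of a triple $(x,y,z)$ is $d(x,y)+d(y,z)-d(x,z)$.

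The letter $C$ denotes positive constants that are independent of $n$, $M$, and all other parameters. Its value may change from line to line. We always assume that $n$ is large in terms of the parameters $\varepsilon$ and $K$ that appear below. Put
\begin{equation*}
L=\log n\qquad\text{and}\qquad a=\frac{L}{\sqrt n}.
\end{equation*}
A quantity is \emph{negligible} if it is at most $n^Ce^{-L^2/C}$. For large $n$, a negligible quantity is smaller than any fixed negative power of $n$.

\section{Basic Tools From Comparison Geometry}

The hinge version of Toponogov's Theorem reads
\begin{equation}\label{top}
c(x,z)\geq\langle \ell_y(x),\ell_y(z)\rangle .
\end{equation}
We record two consequences. If $z$ lies on a segment from $x$ to $x'$, with $d(x,z)=t$ and $d(z,x')=t'$, then for all $y$,
\begin{equation}\label{convex}
\sin(t+t')\,c(z,y)\leq \sin t'\,c(x,y)+\sin t\,c(x',y).
\end{equation}
To see this, apply (\ref{top}) at $z$ and note that $\sin t'\,\ell_z(x)+\sin t\,\ell_z(x')=\sin(t+t')\,\ell_z(z)$. Also, if $(x,y,z)$ has excess $e$, then every hinge at $y$ satisfies
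\begin{equation}\label{excess}
1+\cos\ang(x,y,z)\leq\frac{e}{\sin d(x,y)\,\sin d(y,z)}.
\end{equation}

Bishop's comparison of Jacobians gives
\begin{equation}\label{bishop}
(\ell_y)_*\mu\leq\theta^{-1}\sigma .
\end{equation}
For a unit vector $e$, the even moments of $\langle\,\cdot\,,e\rangle$ on $S^n$ are at most those of a Gaussian with variance $1/n$. So for $\Lambda,t>0$,
\begin{equation}\label{tail}
\int_M e^{\Lambda\langle\ell_y(x),e\rangle}d\mu(x)\leq\theta^{-1}e^{\Lambda^2/2n},\qquad
\mu\{|\langle\ell_y,e\rangle|>t\}\leq2\theta^{-1}e^{-nt^2/2}.
\end{equation}
The choice $e=(1,0)$ gives these bounds for $c(y,\cdot)$. For $t=a$ the second bound is negligible.

On a closed manifold with $\mathrm{Ric}\geq\kappa>0$, the normalized volumes of two sets at distance $t$ have product at most $e^{-\kappa t^2/4}$. This follows from the transport inequality of \cite{OV} (cf.\ \cite{GM}). We use it on $M$, on $S^{n-1}$, and on $SO(n+1)$. The last carries the Hilbert--Schmidt metric, which has $\mathrm{Ric}=\frac{n-1}4$ and makes each orbit map to $S^n$ $1$--Lipschitz. In all three cases we get the following.

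\begin{proposition}\label{conc}
If two sets are at distance at least $t$, then the product of their normalized volumes is at most $e^{-nt^2/20}$.
\end{proposition}

\begin{proposition}\label{short}
There are a $1$--Lipschitz map $G:S^n\to M$ and a Borel set $U\subset S^n$ so that $\sigma(U)\geq\theta/4$ and
\begin{equation*}
\sigma\left(U\cap G^{-1}(E)\right)\leq2\mu(E)\quad\text{for all Borel sets }E\subset M.
\end{equation*}
\end{proposition}

\begin{proof}
Fix $z\in M$, and let $H$ be the closed hemisphere centered at $\ell_z(z)$. The spherical gradient exponential map at $z$ is a $1$--Lipschitz map $G:H\to M$ with $G(\ell_z(x))=x$ whenever $d(z,x)\leq\frac\pi2$ (\cite[Section 3.2]{Pet}, \cite[Chapter 16]{AKP}). Extend $G$ to $S^n$ by reflection in $\partial H$.

Let $J\leq\theta^{-1}$ be the density of $(\ell_z)_*\mu$ with respect to $\sigma$, and set $U=H\cap\{J\geq\frac12\}$. The Bishop--Gromov inequality gives $\int_HJ\,d\sigma\geq\frac12$. Thus $\int_UJ\,d\sigma\geq\frac14$, and $\sigma(U)\geq\theta/4$. Finally, $\sigma(U\cap G^{-1}E)\leq2\int_{H\cap G^{-1}E}J\,d\sigma\leq2\mu(E)$.
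\end{proof}

We fix $G$ and $U$. A \emph{random great circle} $\beta$ is the image of a fixed unit speed great circle under a Haar distributed element of $SO(n+1)$.

\begin{lemma}\label{straight}
For each $t_0\in\R$, the following holds outside an event of negligible probability. For all $t_0\leq t\leq t'\leq t_0+\frac\pi2$,
\begin{equation*}
d\left(G\beta(t),G\beta(t')\right)\geq t'-t-6a .
\end{equation*}
\end{lemma}

\begin{proof}
Since $G\circ\beta$ is $1$--Lipschitz, it suffices to treat $t=t_0$ and $t'=t_0+\frac\pi2$. Choose $x,y\in S^n$ independently. By (\ref{tail}) and Proposition \ref{short}, it is a negligible event that $y\in U$ and $c(Gx,Gy)>a$. The event $|\langle x,y\rangle|>a$ is also negligible. So with probability at least $\theta/5$ we have both $|\langle x,y\rangle|\leq a$ and $d(Gx,Gy)\geq\frac\pi2-2a$.

Let $y'$ be the normalized projection of $y$ to $x^\perp$. The pair $(x,y')$ has the law of $(\beta(t_0),\beta(t_0+\frac\pi2))$, and $d(Gx,Gy')\geq\frac\pi2-4a$ with probability at least $\theta/5$. By Proposition \ref{conc}, the $a$--neighborhood of the corresponding subset of $SO(n+1)$ has negligible complement.
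\end{proof}

\section{The Sphere Theorem}

We deduce Theorem \ref{geometry} from the following statement about finite configurations, whose proof takes up the rest of the paper.

\begin{theorem}\label{config}
Given $\varepsilon>0$, there is a $K\geq1$ so that the following holds for $T=Ka$ and all sufficiently large $n$. If $M$ is simply connected and $F\subset S^n$ has at most $n$ points and diameter at most $\frac\pi2+T$, then there is a map $\phi:F\to M$ with
\begin{equation*}
d(x,y)-\varepsilon T\leq d(\phi(x),\phi(y))\leq d(x,y)\quad\text{for all }x,y\in F.
\end{equation*}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{geometry} assuming Theorem \ref{config}]
We may assume that $\varepsilon$ is small. The sphere contains $\lfloor1/\sin T\rfloor$ points with all pairwise distances equal to $\frac\pi2+T$. Their images prove Part 1.

For Part 2 we use the Euclidean cone over $M$, with
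\begin{equation*}
\langle(r,x),(r',x')\rangle=rr'c(x,x').
\end{equation*}
Given two points $u,u'$ of the cone, choose a segment between their directions. The cone over this segment is a planar sector, and we let $u+u'$ be the vector sum in that sector. By (\ref{convex}), $\langle u+u',v\rangle\leq\langle u,v\rangle+\langle u',v\rangle$ for all $v$. So iterated sums satisfy
\begin{equation}\label{subadd}
\Big\langle\sum u_i,\sum v_j\Big\rangle\leq\sum_{i,j}\langle u_i,v_j\rangle .
\end{equation}

Put $k=\lfloor\sqrt n/3\rfloor$. Choose orthonormal vectors $e_\alpha$, $e^+_{\alpha,i}$, $e^-_{\alpha,i}$ in $\R^{n+1}$, for $\alpha\leq\lfloor\sqrt n\rfloor$ and $i\leq k$. Let $F$ consist of the points
\begin{equation*}
x^\pm_{\alpha,i}=\pm\sqrt{\sin T}\,e_\alpha+\sqrt{1-\sin T}\,e^\pm_{\alpha,i}.
\end{equation*}
Distinct points of $F$ have inner product $0$ or $\pm\sin T$. Theorem \ref{config} therefore applies, and $c(\phi(x),\phi(y))\leq\langle x,y\rangle+\varepsilon T$. Set
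\begin{equation*}
Y^\pm_\alpha=\frac1{k\sqrt{\sin T}}\sum_{i=1}^k\left(1,\phi(x^\pm_{\alpha,i})\right).
\end{equation*}
Since $k\sin T\to\infty$, Inequality (\ref{subadd}) gives
\begin{equation*}
|Y_\alpha^\pm|^2\leq1+2\varepsilon,\qquad\langle Y_\alpha^+,Y_\alpha^-\rangle\leq-1+2\varepsilon,\qquad\langle Y,Y'\rangle\leq2\varepsilon,
\end{equation*}
where $Y$ and $Y'$ belong to different pairs. The first two inequalities force $|Y^\pm_\alpha|\geq1-C\varepsilon$. So the directions of $Y_\alpha^+$ and $Y_\alpha^-$ are at distance $\geq\pi-C\sqrt\varepsilon$, and directions from different pairs are at distance $\geq\frac\pi2-C\varepsilon$. Triangles in $M$ have perimeter at most $2\pi$, so the latter distances are also $\leq\frac\pi2+C\sqrt\varepsilon$. As $\varepsilon$ is arbitrary, Part 2 follows.
\end{proof}

\subsection{The Covering Space of Midpoints}

Fix $p\in M$. For $q\in M$ and $s>0$, the set of \emph{almost midpoints} is
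\begin{equation*}
Z(q,s)=\left\{m\in M\ \middle|\ d(p,m)\leq\tfrac\pi4+s\ \text{ and }\ d(m,q)\leq\tfrac\pi4+s\right\}.
\end{equation*}
The next two lemmas are proven in Subsections \ref{count sect} and \ref{conn sect}. Neither assumes that $M$ is simply connected.

\begin{midpointlemma}\label{midpoint}
There is an integer $N\leq C\theta^{-2}$, depending only on $\theta$, with the following property. If $s\geq a$ and $20L^2\sqrt s\leq\rho\leq1$, then there is a set $Q\subset M$ with $\mu(Q)\geq\frac12$ so that for all $q\in Q$,

\noindent 1. $|c(p,q)|\leq a$, and

\noindent 2. every $\rho$--separated subset of $Z(q,s)$ has at most $N$ points.
\end{midpointlemma}

\begin{connectivitylemma}\label{connect}
Let $\delta\geq a$, and let $A\subset M$ satisfy $\mu(\bar A)\geq1/n$. There are an open set $\Omega\subset M$ and a set $A'$ with $\mu(A')\geq\frac12$ so that
\begin{equation*}
B(A',\delta/10)\subset\Omega\subset B(A,\delta),
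\end{equation*}
$\Omega$ is connected, and $\pi_1(\Omega)\to\pi_1(M)$ is an isomorphism.
\end{connectivitylemma}

For $q$ outside the cut locus of $p$, let $m_q$ be the midpoint of the segment from $p$ to $q$. The two lemmas imply that $m_q$ makes no large jumps off a very small set.

\begin{proposition}\label{sheet}
Let $M$ be simply connected, $K\geq1$, and $T=Ka$. For each $p\in M$ there is a Borel set $E_p$ that contains the cut locus of $p$ and has $\mu(E_p)\leq e^{-4nT^2}$, so that
\begin{equation*}
d(m_q,m_{q'})\leq K^{-1/2}\quad\text{whenever }q,q'\notin E_p\text{ and }d(q,q')\leq2T.
\end{equation*}
\end{proposition}

\begin{proof}
Set
\begin{equation*}
\delta=10^4T,\qquad s=(2N+1)\delta,\qquad\rho=\frac1{2N\sqrt K}.
\end{equation*}
Since $N\leq Cn^{2/13}$, we have
\begin{equation*}
\frac{L^2\sqrt s}{\rho}\leq CKL^{5/2}\,n^{\frac3{13}-\frac14}\longrightarrow0 .
\end{equation*}
This is where the exponent in (\ref{hyp}) comes from. So $\delta\leq\rho$, and the Midpoint Lemma provides a set $Q$. Write $Z_i(q)=Z(q,i\delta)$, and note that
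\begin{equation}\label{interleave}
Z_i(q)\subset Z_{i+1}(q')\quad\text{if }d(q,q')\leq\delta .
\end{equation}

\smallskip\noindent\emph{Step 1: Stable clusters.}
Let $q\in Q$ and $1\leq i\leq j\leq2N+1$. Call two points of $Z_i(q)$ equivalent if they are joined by a $\rho$--chain in $Z_j(q)$, and let $b_{i,j}(q)$ be the number of classes. It is nondecreasing in $i$ and nonincreasing in $j$. Part 1 of the Midpoint Lemma shows that $Z_1(q)\neq\emptyset$, and Part 2 gives $b_{i,j}(q)\leq N$.

Each class has diameter at most $2N\rho=K^{-1/2}$. Indeed, a $\rho$--chain from $m$ that reaches distance $2N\rho$ from $m$ contains, for each $l=0,\dots,N$, a point whose distance from $m$ lies in $[2l\rho,2l\rho+\rho)$. These $N+1$ points would be $\rho$--separated.

The $N+1$ numbers $b_{N+1-k,\,N+1+k}(q)$, $k=0,\dots,N$, are nonincreasing and lie between $1$ and $N$. So two consecutive ones agree. Hence there are $2\leq i\leq j\leq2N$ and a set $A\subset Q$ with $\mu(\bar A)\geq\frac1{2N}$ so that
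\begin{equation*}
b_{i-1,j+1}(q)=b_{i,j}(q)\quad\text{for all }q\in A.
\end{equation*}
Fix these $i$ and $j$, and for $q\in A$ let $\mathcal F(q)$ be the set of classes counted by $b_{i,j}(q)$. By monotonicity, $b_{i-1,j}(q)=b_{i,j}(q)=b_{i,j+1}(q)$. In other words,

\smallskip
\noindent (a) every class meets $Z_{i-1}(q)$, and

\noindent (b) points of $Z_i(q)$ that are joined by a $\rho$--chain in $Z_{j+1}(q)$ are equivalent.

\smallskip\noindent\emph{Step 2: The covering space.}
Let $q_0,q_1\in A$ with $d(q_0,q_1)\leq\delta$. By (\ref{interleave}) and (b), the equivalence relations of $q_0$ and $q_1$ agree on $Z_i(q_0)\cap Z_i(q_1)$. By (\ref{interleave}) and (a), this intersection meets every class of both. We get a bijection $\mathcal F(q_0)\to\mathcal F(q_1)$ that matches classes with a common point. If $q_0,q_1,q_2\in A$ are pairwise within $\delta$, then all three sets $Z_i(q_l)$ contain $Z_{i-1}(q_0)$. So the bijections satisfy the cocycle condition. Gluing the sets $B(q_0,\delta/2)\times\mathcal F(q_0)$ gives a covering space of $B(A,\delta/2)$ with at most $N$ sheets.

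The Connectivity Lemma, applied with radius $\delta/2$, gives a connected, simply connected open set $\Omega$ with
\begin{equation*}
B(A',\delta/20)\subset\Omega\subset B(A,\delta/2)\quad\text{and}\quad\mu(A')\geq\tfrac12 .
\end{equation*}
The cover is trivial over $\Omega$. Suppose that $q\in\Omega$ and $m\in Z_1(q)$. For each $q_0\in A$ with $d(q_0,q)<\delta/2$ we have $m\in Z_2(q_0)\subset Z_i(q_0)$. The class of $m$ in $\mathcal F(q_0)$ is a point of the fiber over $q$, and this point does not depend on $q_0$. Let $\lambda(q,m)$ be the sheet over $\Omega$ that contains it. By construction,

\smallskip
\noindent (c) $\lambda(\cdot,m)$ is constant along any path in $\Omega$ along which $m\in Z_1(\cdot)$;

\noindent (d) if $m,m'\in Z_1(q)$ and $d(m,m')\leq\rho$, then $\lambda(q,m)=\lambda(q,m')$;

\noindent (e) if $\lambda(q,m)=\lambda(q,m')$, then $d(m,m')\leq K^{-1/2}$.

\smallskip\noindent\emph{Step 3: Nearly all segments lie in one sheet.}
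Put $t=\delta/200=50T$. Let $D$ be the set of $q\in B(A',\delta/40)$ that are outside the cut locus of $p$ and satisfy $|d(p,q)-\frac\pi2|\leq t$. By Proposition \ref{conc} and (\ref{tail}),
\begin{equation*}
\mu(M\setminus D)\leq4\theta^{-1}e^{-nt^2/20}.
\end{equation*}
For $q\in D$, set $\lambda(q)=\lambda(q,m_q)$. If $q,q'\in D$ and $d(q,q')\leq3t$, then a segment from $q$ to $q'$ lies in $\Omega$, and $m_q\in Z_1(\cdot)$ along it. So (c) gives
\begin{equation}\label{transport}
\lambda(q',m_q)=\lambda(q).
\end{equation}

Now suppose that $q,q'\in D$ and $\ang(q,p,q')\leq t$. By (\ref{top}), $d(q,q')\leq3t$ and $d(m_q,m_{q'})\leq2t\leq\rho$. So (\ref{transport}) and (d) give $\lambda(q)=\lambda(q')$. Thus the sets of directions
\begin{equation*}
W_\lambda=\left\{\uparrow_p^q\ \middle|\ q\in D,\ \lambda(q)=\lambda\right\}\subset S^{n-1}
\end{equation*}
are at mutual distance at least $t$. By (\ref{bishop}), their union has normalized volume at least $\theta/2$, so one of them, $W_{\lambda_0}$, has normalized volume at least $\theta/2N$. Proposition \ref{conc} bounds the union of the others, and (\ref{bishop}) then gives
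\begin{equation*}
\mu\{q\in D\mid\lambda(q)\neq\lambda_0\}\leq2N\theta^{-2}e^{-nt^2/20}.
\end{equation*}

Let $E_p$ be the complement of $\{q\in D\mid\lambda(q)=\lambda_0\}$. Since $t^2/20=125T^2$ and $nT^2\geq L^2$, we have $\mu(E_p)\leq e^{-4nT^2}$. If $q,q'\notin E_p$ and $d(q,q')\leq2T$, then (\ref{transport}) gives $\lambda(q',m_q)=\lambda_0=\lambda(q',m_{q'})$, and (e) completes the proof.
\end{proof}

\subsection{Extending Past $\frac\pi2$}

\begin{proof}[Proof of Theorem \ref{config} assuming the midpoint and connectivity lemmas]
Let $K$ be large and $T=Ka$. Let $\beta$ be a random great circle, and set $\gamma=G\circ\beta$. We claim that outside an event of negligible probability,
\begin{equation}\label{claim}
d\left(\gamma(0),\gamma(\tfrac\pi2+T)\right)\geq\tfrac\pi2+T-CK^{-1/2}T .
\end{equation}
Assume this, and choose $K$ with $CK^{-1/2}\leq\varepsilon$. Since $\gamma$ is $1$--Lipschitz, (\ref{claim}) implies that $d(\gamma(0),\gamma(t))\geq t-\varepsilon T$ for all $t\in[0,\frac\pi2+T]$. There are fewer than $n^2$ pairs in $F$. So for some $g\in SO(n+1)$, the map $\phi=G\circ g$ has the required property.

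To prove the claim, choose $r$ uniformly in $[\frac\pi2+T,\frac\pi2+T+a]$, independently of $\beta$, and set
\begin{gather*}
p=\gamma(0),\qquad m=\gamma(\tfrac\pi4),\qquad q=\gamma(r-2T),\\
y=\gamma(\tfrac\pi2),\qquad q'=\gamma(r),\qquad w=\gamma(\tfrac{3\pi}4).
\end{gather*}

\smallskip\noindent\emph{Step 1: With probability at least $\theta^2/20$, we have $q,q'\notin E_p$, and the conclusion of Lemma \ref{straight} holds for $t_0=0$ and $t_0=\frac\pi4$.}

The sphere contains $n+1$ points with all pairwise distances equal to $2T$. Rotate them at random, and let $X$ be the number that land in $U$. The mean of $X$ is $(n+1)\sigma(U)$. By Jensen's inequality for $X(X-1)$, a given pair lands in $U$ with probability at least $\sigma(U)^2-\frac1n$. So $\beta(r-2T)$ and $\beta(r)$ both lie in $U$ with probability at least $\theta^2/17$.

Now condition on $\beta(0)$, which fixes $p$ and $E_p$. The conditional laws of $\beta(r-2T)$ and $\beta(r)$ have densities with respect to $\sigma$ that are at most
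\begin{equation*}
\frac\pi a\,(\cos2T)^{-n}\leq\frac\pi a\,e^{3nT^2}.
\end{equation*}
By Propositions \ref{short} and \ref{sheet}, each of these points lies in $U\cap G^{-1}(E_p)$ with probability at most $\frac{2\pi}ae^{-nT^2}$. This is negligible, as are the exceptional events in Lemma \ref{straight}. Step 1 follows.

\smallskip\noindent\emph{Step 2: In this event, $d(p,q')\geq\frac\pi2+T-CK^{-1/2}T$.}

By Lemma \ref{straight}, the triples
\begin{equation*}
(p,q,y),\qquad(m,q,y),\qquad(y,q',w)
\end{equation*}
have excess at most $6a$, and $d(q,y)$ and $d(y,q')$ are within $7a$ of $T$. Up to errors of size $CT$, the distances $d(p,q)$ and $d(p,q')$ equal $\frac\pi2$, and the distances $d(m,q)$ and $d(q',w)$ equal $\frac\pi4$. Fix a segment between each pair of these points. By (\ref{excess}), the middle angles of the three triples are at least $\pi-CK^{-1/2}$.

The first two triples give $\ang(p,q,m)\leq CK^{-1/2}$. The point $m_q$ lies on the segment from $q$ to $p$, so (\ref{top}) gives $d(m_q,m)\leq CK^{-1/2}$. Since $d(q,q')\leq2T$, Proposition \ref{sheet} now gives
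\begin{equation*}
d(m_{q'},m)\leq CK^{-1/2}.
\end{equation*}
As $d(m,w)\geq\frac\pi2-6a$, the triple $(m_{q'},q',w)$ has excess at most $CK^{-1/2}$. By (\ref{excess}), $\ang(p,q',w)\geq\pi-CK^{-1/4}$. Combined with the third triple, this yields
\begin{equation*}
\ang(p,q',y)\leq CK^{-1/4}.
\end{equation*}
Applying (\ref{top}) to this hinge, we get
\begin{equation*}
6a\geq c(p,y)\geq\cos\left(d(p,q')-d(q',y)\right)-CK^{-1/2}T .
\end{equation*}
Since $d(q',y)\geq T-6a$ and $a=T/K$, Step 2 follows.

\smallskip
The point $q'$ is within $a$ of $\gamma(\frac\pi2+T)$. So (\ref{claim}) holds on a subset of $SO(n+1)$ of measure at least $\theta^2/20$. After enlarging $C$, it also holds on the $a$--neighborhood of that subset. The complement of this neighborhood is negligible by Proposition \ref{conc}.
\end{proof}

\subsection{Counting Midpoints}\label{count sect}

We estimate one integral in two ways. Its average over $q$ is bounded above by (\ref{tail}). On the other hand, each almost midpoint contributes a definite amount to it, and separated midpoints contribute on disjoint sets.

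\begin{proof}[Proof of the Midpoint Lemma]
Set $t=1/(L\sqrt{ns})$. The hypotheses give
\begin{equation}\label{params}
nst^2\leq1,\qquad nt^4\leq1,\qquad nta\sqrt s=1,\qquad\frac{20a}t\leq\rho\leq1 .
\end{equation}
Define
\begin{equation*}
\Phi(q)=\int_M\exp\left(nt\,\frac{c(p,z)+c(q,z)}{\sqrt2}\right)d\mu(z).
\end{equation*}
Integrating first in $q$ and then in $z$, and using (\ref{tail}) each time, we get $\int\Phi\,d\mu\leq\theta^{-2}e^{nt^2/2}$. So the set
\begin{equation*}
Q=\left\{q\ \middle|\ |c(p,q)|\leq a\ \text{ and }\ \Phi(q)\leq4\theta^{-2}e^{nt^2/2}\right\}
\end{equation*}
has $\mu(Q)\geq\frac12$.

Let $q\in Q$, and let $m_1,\dots,m_k$ be $\rho$--separated points of $Z(q,s)$ with $k\leq n$. We show that $k\leq C\theta^{-2}$. Since $C\theta^{-2}<n-1$, this proves the lemma.

Write
\begin{equation*}
\ell_{m_i}(p)+\ell_{m_i}(q)=\sqrt2\,(b_i,e_i)\in\R\oplus T_{m_i}M .
\end{equation*}
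Then $b_i\geq\sqrt2\cos(\frac\pi4+s)\geq1-2s$. By (\ref{top}), $b_i^2+|e_i|^2\leq1+c(p,q)\leq1+s$. Hence $|e_i|^2\leq5s$.

Let $X$ be the set of points $x$, outside the cut loci of all the $m_i$, so that for all $i\neq j$,
\begin{equation*}
|c(m_i,x)|\leq a,\qquad|\langle\ell_{m_i}(x),(0,e_i)\rangle|\leq a|e_i|,\qquad|\langle\ell_{m_j}(x),(0,\uparrow_{m_j}^{m_i})\rangle|\leq a .
\end{equation*}
By (\ref{tail}), the complement of $X$ has negligible measure, so $\mu(X)\geq\frac12$. For $x\in X$, let $z_i(x)$ be the point at distance $t$ from $x$ on the segment from $x$ to $m_i$. The map $z_i$ is injective.

\smallskip\noindent\emph{The contribution of $z_i(X)$.}
Write $d(m_i,x)=\frac\pi2-u$, so that $|u|\leq2a\leq t/10$, and put $z=z_i(x)$. By (\ref{top}),
\begin{align*}
\frac{c(p,z)+c(q,z)}{\sqrt2}&\geq b_i\sin(u+t)+\cos(u+t)\langle e_i,\uparrow_{m_i}^x\rangle\\
&\geq u+t-C\left(st+t^3+a\sqrt s\right).
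\end{align*}
By Bishop's comparison, the Jacobian of $z_i$ at $x$ is at least
\begin{equation*}
\left(\frac{\cos(u+t)}{\cos u}\right)^{n-1}\geq\exp\left(-nut-\tfrac12nt^2-Cnt^4\right).
\end{equation*}
By (\ref{params}), the product of this Jacobian and the integrand of $\Phi(q)$ at $z$ is at least $e^{nt^2/2-C}$. So the part of the integral over $z_i(X)$ is at least $\frac12e^{nt^2/2-C}$.

\smallskip\noindent\emph{The sets $z_i(X)$ are disjoint.}
Let $j\neq i$, and put $\eta=d(m_i,m_j)>\rho$. For $x\in X$, Inequality (\ref{top}) at $m_j$ gives $c(m_i,x)\geq\cos\eta\,c(m_j,x)-a\sin\eta$. Therefore
\begin{equation*}
c(m_j,x)-c(m_i,x)\leq2a\eta .
\end{equation*}
Apply (\ref{convex}) to the segment from $x$ to $m_i$ and the point $z=z_i(x)$, once with $y=m_j$ and once with $y=m_i$. In the second case it is an equality. Subtracting, and using (\ref{params}),
\begin{align*}
\sin d(m_i,x)\,\big(c(m_i,z)-c(m_j,z)\big)&\geq(1-\cos\eta)\sin t-2a\eta\\
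&\geq\eta\left(\frac{t\eta}{10}-2a\right)>0 .
\end{align*}
So every point of $z_i(X)$ is strictly closer to $m_i$ than to any other $m_j$.

\smallskip
It follows that $\frac k2e^{nt^2/2-C}\leq\Phi(q)\leq4\theta^{-2}e^{nt^2/2}$, and hence $k\leq C\theta^{-2}$.
\end{proof}

\subsection{The Fundamental Group of the Typical Points}\label{conn sect}

For a symmetric bilinear form $S$ on a tangent space of $M$, let $\mathcal T(S)$ be the sum of its $n-2$ largest eigenvalues. Equivalently, $\mathcal T(S)$ is the largest trace of $S$ on a subspace of codimension two. So $\mathcal T$ is convex and monotone. If $\mathcal T(S)<0$, then $S$ has at least three negative eigenvalues.

We will construct a function that is small on most of $M$, is large far from $A$, and satisfies $\mathcal T(\Hess)<0$ wherever it is not small.

\begin{proof}[Proof of the Connectivity Lemma]
\emph{Step 1: A function with very negative Laplacian.}
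Choose a smooth $h_0:M\to[0,1]$ that vanishes on $B(A,\delta/4)$, equals $1$ outside $B(A,\delta/2)$, and has Lipschitz constant at most $5/\delta\leq\sqrt n/4$. By Proposition \ref{conc}, $\int h_0\,d\mu$ is negligible.

Let $P_t=e^{t\Delta}$ be the heat semigroup. Put $\kappa=\frac{n-1}2$, define $t_1$ by $e^{\kappa t_1}=n^5$, and set
\begin{equation*}
h=n^3\int_0^{t_1}e^{\kappa t}P_th_0\,dt .
\end{equation*}
Then $h$ is smooth and nonnegative, and $\int h\,d\mu$ is negligible. So $A'=\{h\leq\frac14\}$ has $\mu(A')\geq\frac12$.

Since $\mathrm{Ric}\geq n-1$, the Bochner formula shows that $P_t$ multiplies Lipschitz constants by at most $e^{-2\kappa t}$. As $\diam M\leq\pi$, it follows that
\begin{equation*}
P_{t_1}h_0\leq\int h_0\,d\mu+\tfrac\pi4\sqrt n\,n^{-10}\leq n^{-9}.
\end{equation*}
Integrating by parts in $t$ gives
\begin{equation}\label{laplace}
\Delta h=n^3\left(n^5P_{t_1}h_0-h_0\right)-\kappa h\leq1-\kappa h .
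\end{equation}
Laplacian comparison gives $P_t(d(x,\cdot)^2)(x)\leq2nt$. So $|P_th_0-h_0|\leq\frac14\sqrt n\sqrt{2nt}\leq\frac12$ for $t\leq n^{-2}$. Hence $h\geq n/2\geq1$ outside $B(A,\delta/2)$.

\smallskip\noindent\emph{Step 2: From the Laplacian to $\mathcal T$.}
Put $\Lambda=8/\delta^2\leq8n/L^2$, and define the continuous function
\begin{equation*}
f(y)=\min_{x\in M}\left\{h(x)+\tfrac\Lambda2d(x,y)^2\right\}.
\end{equation*}
By Step 1,
\begin{equation}\label{levels}
f\geq1\ \text{ outside }B(A,\delta),\qquad f<\tfrac13\ \text{ on }B(A',\delta/10).
\end{equation}

Fix $y\in M$, let $x$ realize the minimum, and let $\omega:[0,1]\to M$ be a segment from $y$ to $x$. The function $\frac12d(\cdot,y)^2$ has a smooth upper support function at $x$ whose Hessian has all eigenvalues $\leq1$. Since $x$ is a minimum, all eigenvalues of $\Hess h$ at $x$ are $\geq-\Lambda$. Therefore
\begin{equation*}
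\mathcal T(\Hess_xh)\leq\Delta h(x)+2\Lambda .
\end{equation*}

For small $v\in T_yM$, let $v(\tau)$ be its parallel extension along $\omega$, and let $\omega_v(\tau)=\exp_{\omega(\tau)}v(\tau)$. Define
\begin{equation*}
\varphi_y(\exp_yv)=h(\omega_v(1))+\tfrac\Lambda2\int_0^1|\omega_v'|^2\,d\tau .
\end{equation*}
Then $\varphi_y$ is smooth near $y$, and $\varphi_y\geq f$ with equality at $y$. By the second variation formula and $\sec\geq1$,
\begin{equation*}
\Hess\varphi_y(v,v)\leq\Hess h(v(1),v(1))-\Lambda\,|v\wedge\omega'(0)|^2 .
\end{equation*}
On a subspace of codimension two, the form $|v\wedge\omega'(0)|^2$ has trace at least $(n-3)\,d(x,y)^2$. Together with (\ref{laplace}), this shows that at $y$,
\begin{align*}
\mathcal T(\Hess\varphi_y)&\leq1+2\Lambda-\kappa h(x)-(n-3)\Lambda\,d(x,y)^2\\
&\leq1+2\Lambda-\kappa f(y).
\end{align*}
The right side is negative when $f(y)\geq\frac14$, because $\Lambda\leq8n/L^2$.

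\smallskip\noindent\emph{Step 3: Smoothing.}
We use Richberg's method. Add a small positive multiple of $d(y,\cdot)^2$ to $\varphi_y$, and then subtract a much smaller positive constant. This gives a smooth function $\psi_y$ on a small closed ball $B_y$ around $y$ with these properties:

\smallskip
\noindent (i) $\psi_y(y)<f(y)$, $\psi_y>f$ on $\partial B_y$, and $\psi_y>f-\frac1{100}$ on $B_y$;

\noindent (ii) $\mathcal T(\Hess\psi_y)<0$ on $B_y$ if $B_y$ meets $\{f\geq\frac13\}$.

\smallskip\noindent
For (ii), we take $B_y$ so small that $f$ oscillates by less than $\frac1{12}$ on it. Finitely many of the open sets $\{\psi_y<f\}$ cover $M$. At each point, let $\tilde f$ be the regularized minimum of those of the corresponding $\psi_y$ that are defined there.

Recall that the regularized minimum is a smooth, concave function whose partial derivatives are nonnegative and sum to $1$. It is as close to the minimum as we wish, and it is independent of any argument that exceeds the minimum by a prescribed amount (see \cite[Lemma I.5.18]{Dem}). So by (i), if the regularization is fine enough, $\tilde f$ is smooth and $|\tilde f-f|<\frac1{50}$. Moreover, $\Hess\tilde f$ is bounded above by a convex combination of the $\Hess\psi_y$. By (ii), $\mathcal T(\Hess\tilde f)<0$ on the compact set $\{f\geq\frac13\}$.

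These properties survive a $C^2$--small perturbation, so we may assume that $\tilde f$ is a Morse function and that $\frac12$ is a regular value. Set $\Omega=\{\tilde f<\frac12\}$. By (\ref{levels}),
\begin{equation*}
B(A',\delta/10)\subset\Omega\subset B(A,\delta).
\end{equation*}
Every critical point of $\tilde f$ outside $\Omega$ has index at least $3$. So up to homotopy, $M$ is obtained from $\Omega$ by attaching cells of dimension at least $3$. Hence $\Omega$ is connected, and $\pi_1(\Omega)\to\pi_1(M)$ is an isomorphism.
\end{proof}

With both lemmas established, Theorem \ref{config}, Theorem \ref{geometry}, and the Main Theorem follow.

\end{document}
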